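\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}

\begin{document}

\title{The volume growth of connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\small{\bf Abstract:}
For every left invariant Riemannian metric on a simply connected solvable
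Lie group, large balls have volume comparable to $r^{D/2}e^{vr}$. Here
$D\ge0$ is an integer, $v=\max_{\|H\|=1}\tr^+(\ad H)$, and $\tr^+$ is the
sum of the positive real parts of the eigenvalues. For an arbitrary
connected Lie group, and hence for every homogeneous Riemannian manifold,
we express the growth rate $v$ through the adjoint representation and show
that the volume equals $e^{vr}$ up to a polynomial factor.
\end{quote}

\section{Introduction}

The exponential volume growth rate, or volume entropy, of a homogeneous
Riemannian manifold is
$$v=\lim_{r\to\infty}\frac1r\log\vol(B_r),$$
where $B_r$ is a ball of radius $r$. It is an upper bound for the Cheeger
constant $h$, and $v^2/4$ is an upper bound for the bottom of the spectrum
\cite{Bro}. It is a lower bound for the topological entropy of the geodesic
flow of any compact quotient \cite{Man}.

Guivarc'h \cite{Gui} and Jenkins \cite{Jen} proved that a connected Lie
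group grows polynomially if all operators $\ad X$ have purely imaginary
spectrum, and exponentially otherwise. In the first case $\vol(B_r)$ is
asymptotic to a multiple of $r^d$ for an explicit integer $d$, see
\cite{Bre}. Much less is known in the second case. Symmetric spaces of
noncompact type were treated by Knieper \cite{Kni}. For reductive groups
the metric is described up to a bounded error by Abels and Margulis
\cite{AM}; see also the survey \cite[\S4.4]{Nev}.

For a simply connected solvable group, Peyerimhoff and Samiou \cite{PS}
found the formula $h=\max_{\|H\|=1}\tr(\ad H)$. In negative curvature this
number equals $v$, by work of Connell \cite{Con}. It vanishes, however, for
all unimodular solvable groups, however fast they grow. For the standard
metric on Sol, Schwartz \cite{Sch} showed by an analysis of the cut locus
that the volume is comparable to $e^r$; he attributes an earlier proof of
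$v=1$ to Kopczy\'nski. Garc\'\i a-Lara \cite{GL} computed $v$ for the
metrics $dt^2+\sum e^{-2a_it}dx_i^2$ on the groups $\R^n\rtimes\R$. To our
knowledge, neither the rate nor the order of growth has been determined for
general solvable groups.

We determine both. In Section 2 we prove for every connected Lie group that
$$ce^{vr}\le\vol(B_r)\le Cr^\kappa e^{vr},\qquad
v=\sup_{g}\frac{\sum_i\log^+|z_i(g)|}{d(1,g)},$$
where the $z_i(g)$ are the eigenvalues of $\Ad g$ (Theorem \ref{rate}).
This holds as well for homogeneous spaces and for Finsler, sub-Riemannian
and word metrics. For Riemannian metrics on solvable groups it says that
$v$ is obtained from the formula of \cite{PS} by discarding the eigenvalues
with negative real part. In Section 3 we prove that in the simply connected
solvable case $\vol(B_r)$ lies between two constant multiples of
$r^{D/2}e^{vr}$, where the integer $D$ is given by a finite algebraic
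computation (Theorem \ref{order}).

\section{The exponential growth rate}

Let $G$ be a connected Lie group with Lie algebra $\g$ and right Haar
measure $\mu$. By a \emph{length} we mean a function
$|\cdot|:G\to[0,\infty)$ with $|1|=0$, $|g^{-1}|=|g|$ and
$|gg'|\le|g|+|g'|$, such that the balls $B_r=\{|g|\le r\}$ are compact,
$B_1$ is a neighbourhood of $1$, and $B_r=(B_1)^r$ for integers $r\ge1$.
We put
$$V(r)=\mu(B_r),\qquad \lambda(g)=\sum_i\log^+|z_i(g)|,$$
where the eigenvalues $z_i(g)$ of $\Ad g$ are counted with multiplicity.
As $B_r$ is symmetric, $V(r)$ is also its left Haar measure.

The main example is $|g|=d(o,go)$, where $G$ acts on a Riemannian manifold
transitively, isometrically and with compact stabilizers. Then $V(r)$ is a
constant multiple of the volume of a ball of radius $r$. Left invariant
Finsler and sub-Riemannian metrics, and word metrics of compact symmetric
neighbourhoods of $1$, also define lengths. The letters $c,C,\kappa$ denote
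positive constants which may change from line to line.

The first lemma shortens long words in a nilpotent group, at the price of
using complex exponents. The iteration in its proof is analogous to the
recombination of measures in \cite{LL}.

\begin{lm}\label{sparse}
Let $U$ be a simply connected complex nilpotent Lie group of dimension at
most $n$, where $n\ge1$, and let $X_1,\dots,X_p$ lie in its Lie algebra.
There are $z_1,\dots,z_p\in\C$, at most $n^2$ of them nonzero, such that
$|z_i|\le p^{2n^2+2}$ and
$$\exp(X_1)\cdots\exp(X_p)=\exp(z_1X_1)\cdots\exp(z_pX_p).$$
\end{lm}

\begin{proof}
The map $F(z)=\log(\exp(z_1X_1)\cdots\exp(z_pX_p))$ has at most $n$
components, each a polynomial of degree at most $n$. Put $M=n^2+1$, and
suppose that $z$ has $q\ge M$ nonzero coordinates. Divide them into $M$
blocks of at least $q/(2M)$ coordinates each, and write
$z=z^{(1)}+\dots+z^{(M)}$ accordingly. The homogeneous parts of the
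components of
$$w\mapsto F\Big(\sum_j(1+w_j)z^{(j)}\Big)-F(z)$$
are at most $n^2<M$ homogeneous polynomials of positive degree on $\C^M$.
They therefore have a common zero $w\ne0$. After scaling, $\max_j|w_j|=1$
and some $w_j$ equals $-1$. Replacing $z$ by $\sum(1+w_j)z^{(j)}$ preserves
$F(z)$, at most doubles $\max|z_i|$, and leaves at most $q(1-\frac1{2M})$
nonzero coordinates. Starting from $(1,\dots,1)$, we reach a vector with
fewer than $M$ nonzero coordinates in at most $2M\log p$ steps.
\end{proof}

We shall use the lemma when $U$ is normal in a larger complex Lie group.
Given elements $l_i$ of that group, we apply it to the vectors
$\Ad(l_1\cdots l_{i-1})X_i$ and obtain
\begin{equation}\label{sparse2}
\exp(X_1)l_1\cdots\exp(X_p)l_p=\exp(z_1X_1)l_1\cdots\exp(z_pX_p)l_p ,
\end{equation}
with the same bounds on $z$. These bounds do not depend on the $l_i$.

For words of bounded length, volumes are controlled by Jacobians. This is
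the principle of bounded complexity familiar from Yomdin's work \cite{Yom}.
By \emph{definable} we mean definable in the real field with the
exponential function. This structure is o-minimal \cite{Wil}. In
particular it has definable choice and $C^1$ cell decomposition, and the
finite members of a definable family have bounded cardinality \cite{vdD}.

\begin{lm}\label{section}
Let $\Phi_t:X_t\to Y$ be a definable family of maps from subsets of $\R^p$
to a definable $n$-manifold with a volume form $\omega$. There are a
constant $C$ and sets $\Sigma_t\subset X_t$, each a finite disjoint union
of $n$-dimensional $C^1$ submanifolds on which $\Phi_t$ is $C^1$, such that
$$\int_{\Phi_t(X_t)}|\omega|=\int_{\Sigma_t}|\Phi_t^*\omega|,\qquad
\mathcal H^n\big(L^{-1}(\Sigma_t)\cap[-R,R]^p\big)\le CR^n$$
for all $t$, all $R>0$ and all affine automorphisms $L$ of $\R^p$.
\end{lm}

\begin{proof}
Choose a definable family $\Sigma_t'\subset X_t$ which $\Phi_t$ maps
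bijectively onto $\Phi_t(X_t)$. Then $\dim\Sigma'_t\le n$. Let $\Sigma_t$
be the union of the $n$-cells in a $C^1$ cell decomposition of $\Sigma'_t$
adapted to $\Phi_t$. The other cells have negligible image, so the identity
is the change of variables formula. The sets $L^{-1}(\Sigma_t')$ form a
definable family. For each coordinate projection of such a set to $\R^n$,
almost all fibres are finite, and hence have uniformly bounded cardinality.
Summing over the projections gives the bound on the Hausdorff measure.
\end{proof}

We also need the Jacobian of a product. Let $\omega$ be a right invariant
form of top degree $n$ on a real or complex Lie group. Let $\Lambda(g)$ be
the automorphism induced by $\Ad g$ on the full exterior algebra of the Lie
algebra. For $g=g_1\cdots g_p$ and $\xi_j=dg_j\,g_j^{-1}$ we have
$dg\,g^{-1}=\sum_j\Ad(g_1\cdots g_{j-1})\xi_j$. So the pull-back of
$\omega$ under multiplication, evaluated on $n$ tangent vectors, is a sum
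of $p^n$ terms
\begin{equation}\label{jac}
\pm\,\omega\Big(\eta_1\wedge\Lambda(g_1)\big(\eta_2\wedge\Lambda(g_2)
(\cdots\wedge\Lambda(g_{p-1})\eta_p)\big)\Big),
\end{equation}
where $\eta_j$ is a possibly empty exterior product of values of $\xi_j$.
Each of $\Lambda(g_1),\dots,\Lambda(g_{p-1})$ occurs exactly once in each
term.

We can now determine the growth rate.

\begin{thm}\label{rate}
Let $G$ be a connected Lie group with a length. Then
$v=\sup_{|g|>0}\lambda(g)/|g|$ is finite, and
$$ce^{vr}\le V(r)\le Cr^\kappa e^{vr}\qquad\text{for all }r\ge1 .$$
\end{thm}

\begin{proof}
It suffices to consider integers $r$. We use the following fact twice. If
$G_1$ is a closed subgroup of a Lie group $G_2$ and $\Omega$ is a compact
neighbourhood of $1$ in $G_2$, then the right Haar measures satisfy
\begin{equation}\label{thick}
\mu_{G_2}(\Omega E)\ge c\,\mu_{G_1}(E)\qquad\text{for compact }E\subset G_1 .
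\end{equation}
Indeed, for a small transversal $\Delta\subset\Omega$ the multiplication
$\Delta\times G_1\to G_2$ is an open embedding, and it pulls $\mu_{G_2}$
back to the product of a measure on $\Delta$ with $\mu_{G_1}$.

\emph{The lower bound.} Finitely many left translates of $B_1$ cover $B_2$,
so $V(r+1)\le CV(r)$. Take a maximal family of disjoint sets $g_iB_1$ with
$g_i\in B_r$. It has at most $V(r+1)/V(1)$ members, and the sets
$g_iB_{r'+2}$ cover $B_{r+r'}$. Thus $V(r+r')\le CV(r)V(r')$. By
subadditivity, $v_0=\lim\frac1r\log V(r)$ exists and $V(r)\ge ce^{v_0r}$.

Given $g\in G$, let $\g^+\subset\g$ be the spectral subspace of $\Ad g$ for
the eigenvalues of modulus greater than $1$. It is a subalgebra, it meets
the centre trivially, and $\ad X$ is nilpotent for $X\in\g^+$. Hence
$X\mapsto\Ad\exp X$ is injective and proper on $\g^+$, and $G^+=\exp\g^+$
is a closed subgroup. Conjugation by $g$ multiplies its Haar measure by
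$e^{\lambda(g)}$. For $E=G^+\cap B_1$, \eqref{thick} gives
$$V(k|g|+2)\ge\mu(B_1g^kE)=\mu(B_1g^kEg^{-k})\ge c(g)\,e^{k\lambda(g)} .$$
Letting $k\to\infty$ we get $\lambda(g)\le v_0|g|$. So $v\le v_0$, which
proves the lower bound. Moreover $\lambda(g)\le v|g|$ for all $g$,
including those of length zero.

\emph{Reduction to an algebraic group.} Pull $|\cdot|$ and $\lambda$ back
to the universal cover $\tilde G$, and choose a compact set
$\Omega\subset\tilde G$ with image $B_1$. By Ado's theorem we may assume
$\g\subset\mathfrak{gl}_d(\R)$. Let $\mathbf G\subset GL_d(\C)$ be the
Zariski closure of the corresponding analytic subgroup, and let $\hat G$ be
the identity component of the Lie group $\mathbf G(\R)$. By a theorem of
Chevalley \cite[II.7.9]{Bor}, $[\hat\g,\hat\g]=[\g,\g]$. Hence, if
$\pi:G'\to\hat G$ is the universal covering, then $\tilde G$ is a closed
normal subgroup of $G'$. For $g\in\tilde G$ we have
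$\lambda(\pi g)=\lambda(g)$, the left side being computed on $\hat\g$. Fix
a compact neighbourhood $\Omega'$ of $1$ in $G'$. By \eqref{thick},
$V(r)\le C\mu_{G'}(\Omega'\Omega^r)$.

Write $\hat G=U\rtimes L$, with $U$ the unipotent radical and $L$ connected
reductive. By the Iwasawa decomposition of $L$, there is a closed, simply
connected, cocompact subgroup $P\subset\hat G$. Let $P'\subset G'$ be its
lift. Then $G'/P'\to\hat G/P$ is a covering whose deck group $\ker\pi$ is
finitely generated and abelian. Lift a Riemannian metric to $G'/P'$. The
action of $G'$ commutes with the cocompact action of $\ker\pi$, so the
elements of $\Omega\cup\Omega'$ move all points by a uniformly bounded
distance. Therefore $\Omega'\Omega^r$ moves a base point by at most $Cr$.
A ball of radius $Cr$ contains at most $Cr^\kappa$ points of any orbit of
$\ker\pi$. It follows that $\pi$ is at most $Cr^\kappa$-to-one on
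$\Omega'\Omega^r$, and
\begin{equation}\label{reduce}
V(r)\le Cr^\kappa\mu_{\hat G}\big(\pi(\Omega'\Omega^r)\big).
\end{equation}

\emph{The upper bound.} We use the Cartan decomposition $L=KZAK$. Here $K$
is a maximal compact subgroup of $[L,L]$, $Z$ is a compact central torus,
and $A$ is the identity component of a maximal split torus. The group $K$
is the image of a compact subset of $\tilde G$, because
$[\mathfrak l,\mathfrak l]\subset\g$. Also $\lambda(ul)=\lambda(l)$ for
$u\in U$, because $U$ acts trivially on the composition factors of
$\hat\g$. Suppose that $g\in\tilde G$ and that $\pi g$ has $L$-component
$kzak'$. With bounded lifts $\tilde k,\tilde k'\in\tilde G$ we get
\begin{equation}\label{cartan}
\lambda(a)=\lambda(za)=\lambda(\tilde k^{-1}g\tilde k'^{-1})\le v|g|+C .
\end{equation}

Now let $g=g_1\cdots g_r$ with $g_i\in\Omega$, and write
$\pi g_i=\exp(X_i)l_i$ with bounded $X_i\in\mathfrak u$ and $l_i\in L$. Put
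$m=(\dim\hat G)^2+1$. By \eqref{sparse2},
$$\pi g=\exp(Y_1)l_1'\cdots\exp(Y_m)l_m',\qquad
Y_j\in\mathfrak u_\C,\quad\|Y_j\|\le Cr^\kappa,$$
where the $l_j'$ arise by cutting the word $l_1\cdots l_r$ into $m$
possibly empty subwords. Their Cartan components $a_j\in A$ satisfy
$\|\log a_j\|\le Cr$ and, by \eqref{cartan},
\begin{equation}\label{budget}
\lambda(a_1)+\dots+\lambda(a_m)\le vr+C .
\end{equation}
Up to bounded factors we may take the $a_j$ in a fixed lattice of $A$. Put
$W_R=\{w\in\mathbf G:\|w\|,\|w^{-1}\|\le R\}$. We conclude that
$\pi(\Omega'\Omega^r)$ is covered by at most $Cr^\kappa$ sets
$$\hat G\cap W_Ra_1W_R\cdots a_mW_R$$
with $R=Cr^\kappa$ and with $a_j\in A$ satisfying \eqref{budget}.

Such a set is the image of the map $\Phi(w)=w_0a_1w_1\cdots a_mw_m$,
restricted to those $w\in W_R^{m+1}$ for which $\Phi(w)\in\hat G$. These
maps form a semialgebraic family with parameters $R$ and $a_j$. The right
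invariant volume form $\omega$ of $\hat G$ extends holomorphically to
$\mathbf G$. The group $\Ad A$ is diagonalizable, so
$\|\Lambda(a)\|\le Ce^{\lambda(a)}$ for $a\in A$. By \eqref{jac}, the
Euclidean norm of $\Phi^*\omega$ on $W_R^{m+1}$ is at most
$CR^\kappa\prod_je^{\lambda(a_j)}$. Lemma \ref{section} shows that each of
our sets has measure at most $Cr^\kappa e^{vr}$. Together with
\eqref{reduce} this proves the theorem.
\end{proof}

Suppose now that $G$ is solvable or, more generally, amenable, and let
$n=\dim G$. On each composition factor of $\g_\C$ the radical acts by
scalars, and a Levi subgroup is compact. Hence the moduli of the
eigenvalues of $\Ad g$ are $e^{\alpha_1(g)},\dots,e^{\alpha_n(g)}$ for
certain homomorphisms $\alpha_i:G\to\R$. We identify such homomorphisms
with their differentials, and we put
$$\W=\Big\{\sum_{i\in I}\alpha_i\ :\ I\subset\{1,\dots,n\}\Big\}\subset\g^* .$$

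\begin{coro}\label{solv}
For a left invariant Riemannian metric on a connected amenable Lie group,
$$v=\max_{\psi\in\W}\|\psi\|=\max_{H\in\g,\ \|H\|=1}\tr^+(\ad H).$$
\end{coro}

\begin{proof}
We have $\lambda(g)=\max_{\psi\in\W}\psi(g)$ and
$\tr^+(\ad H)=\max_{\psi\in\W}\psi(H)$. Integration along curves gives
$\psi(g)\le\|\psi\|\,|g|$. Equality holds for $g=\exp H$ if $H$ is the
vector dual to $\psi$. Now apply Theorem \ref{rate}.
\end{proof}

Remarks: For simply connected solvable groups, the formula of \cite{PS}
reads $h=\|\alpha_1+\dots+\alpha_n\|$. So $h=v$ holds exactly when no
partial sum of the $\alpha_i$ is longer than the full sum. For
$\R^n\rtimes\R$ with a diagonal action we recover the formula of \cite{GL}.

In the unimodular case $v=\frac12\max_{\|H\|=1}\sum_i|\alpha_i(H)|$. For
instance, let $\rho$ be the sum of the positive roots, with multiplicities,
of a symmetric space of noncompact type and higher rank. The horospheres
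orthogonal to $\rho$ have $h=0$. Their growth rate is
$\frac12\max_w\|(w\rho)|_{\ker\rho}\|$, where $w$ runs over the Weyl group.

\section{The polynomial factor}

Let $G$ be a simply connected solvable Lie group of dimension $n$ with a
left invariant Riemannian metric. Put $N=[G,G]$, with Lie algebra $\n$. If
$v=0$, then $V(r)$ is comparable to an integral power of $r$ by \cite{Gui};
see \cite[Corollary 1.6]{Bre}. We therefore assume $v>0$, and we put
$$\M=\{\chi\in\W:\|\chi\|=v\}.$$
Fix a Cartan subalgebra $\h$, so that $\g=\h+\n$. Let
$\g_\C=\bigoplus\g_\beta$ be the decomposition into generalized root
spaces of $\h$. We regard the roots $\beta$ as complex linear forms on $\g$
vanishing on $\n$, and also as homomorphisms $G\to\C$. Their real parts
are the $\alpha_i$.

For $\chi\in\M$ let $H^0_\chi$ be the unit vector dual to $\chi/v$. We
claim that there is $q_\chi\in N$ such that
\begin{equation}\label{position}
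H_\chi:=\Ad(q_\chi)H^0_\chi\ \in\bigoplus_{\beta(H_\chi)=0}\g_\beta .
\end{equation}
Let $\mathfrak e$ be the generalized null space of $\ad H_\chi^0$. It is a
subalgebra. Its weights on $\mathfrak e_\C$ are the roots vanishing at
$H^0_\chi$, and its weights on $(\g/\mathfrak e)_\C$ are the other roots.
Since $\mathfrak e+\n=\g$, it contains a vector $X$ at which no nonzero
root vanishes. The generalized null space of $\ad X$ is then a Cartan
subalgebra of $\g$ contained in $\mathfrak e$. All Cartan subalgebras are
conjugate under $N$ \cite[VII, \S3.4]{Bou}. Conjugating this one to $\h$
gives \eqref{position}.

By the Cauchy--Schwarz inequality,
\begin{equation}\label{gap}
\psi(H_\chi)<v=\chi(H_\chi)\qquad\text{for }\psi\in\W\setminus\{\chi\}.
\end{equation}
In particular no nonzero $\alpha_i$ vanishes at $H_\chi$, since one of
$\chi\pm\alpha_i$ belongs to $\W$.

Next we remove the imaginary parts of the roots by passing to the real
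shadow of $G$. The construction goes back to \cite{AG}; see also
\cite{Bre,Cor}. Let $\theta(g)$ be the automorphism of $G$ which acts on
$\g_\beta$ as $e^{i\im\beta(g)}$. The closure $T$ of $\theta(G)$ is a
compact torus, and it acts trivially on $\h$ and on $G/N$. We write
$\dot\theta$ for the differential of $\theta:G\to T$. From now on the
product of $G$ is denoted by $x\circ y$, and
$$xy=x\circ\theta(x)^{-1}(y)$$
defines a second Lie group $S$ on the same manifold. Its bracket is
$[X,Y]_\g-\dot\theta(X)Y+\dot\theta(Y)X$. \emph{Products, brackets, $\exp$
and $\Ad$ will refer to $S$.}

The torus $T$ acts on $S$ by automorphisms, and the two products agree on
$N$ and modulo $N$. A product $g_1\cdots g_p$ equals
$g_1'\circ\dots\circ g_p'$ for suitable $g_i'$ in the $T$-orbit of $g_i$,
and conversely. If a curve $\gamma$ has left trivialized velocity $w$ in
$G$, then $\gamma^{-1}\dot\gamma=\theta(\gamma)w$ in $S$.

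For $X\in\h$, the new operator $\ad X$ has the single eigenvalue
$\re\beta(X)$ on $\g_\beta$. So the Lie algebra $\s$ of $S$ is completely
solvable, with roots $\alpha_1,\dots,\alpha_n$, and $\exp:\s\to S$ is a
diffeomorphism. The spaces
$\s_\alpha=\g\cap\bigoplus_{\re\beta=\alpha}\g_\beta$ form a $T$-invariant
grading of $\s$. The subalgebra $\s_0$ is nilpotent and contains $\h$. It
also contains each $H_\chi$, by \eqref{position} and the remark following
\eqref{gap}. We have $S=NS_0$ with $S_0=\exp\s_0$.

We identify $N$, $N_\C$ and $S_0$ with their Lie algebras by $\exp$, so
that their elements have norms $\|\cdot\|$. For $y\in S_0$, the operator
$\Ad y$ on $\s_\alpha$ is $e^{\alpha(y)}$ times a polynomial in $y$. Write
the elements of $S$ as $uy$, with $u\in N$ and $y$ in a complement of
$\n\cap\h$ in $\h$. In these coordinates the group law of $S$ is definable.
Finally, $G$ and $S$ have the same left Haar measure and the same modular
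function, so $\mu$ is a right Haar measure of $S$.

To each $\chi\in\M$ we attach dilations of $S_0$ in which $H=H_\chi$ has
weight two. Such weights occur in the central limit theorem for random
walks with drift on nilpotent groups, see \cite{BB}. Let $\f_j$ be spanned
by the iterated brackets, of length at least one and total weight at least
$j$, whose entries are taken from $\s_0$ with weight $1$ or from the orbit
$TH$ with weight $2$. This is a finite $T$-invariant filtration with
$$\f_1=\s_0,\qquad H\in\f_2\subset\R H+\n,\qquad\f_3\subset\n,\qquad
[\f_i,\f_j]\subset\f_{i+j}.$$
Choose $T$-invariant complements $\f_j=E_j\oplus\f_{j+1}$ with
$E_1\subset\ker\chi$. Let $\delta_s=\delta_s^\chi$ be multiplication by
$s^j$ on $E_j$, and let $H'=H'_\chi$ be the $E_2$-component of $H$. For
$\psi\in\W$ and $s\ge1$ we have
\begin{equation}\label{scale}
\chi(\delta_sx)=s^2\chi(x),\qquad
\psi(\delta_sx)=s^2\,\frac{\psi(H)}{v}\,\chi(x)+O(s\|x\|).
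\end{equation}

The rescaled product $x*_sy=\delta_s^{-1}(\delta_sx\,\delta_sy)$ is a
polynomial in $x$, $y$ and $1/s$. As $s\to\infty$ it converges to the
product of the associated graded group $S_\infty$, whose Lie algebra is
generated by $E_1$ and $TH'$. For $y=\sum y^{(j)}$ with $y^{(j)}\in E_j$
put
$$\nu_\chi(y)=\max\big(1,\max_j\|y^{(j)}\|^{1/j}\big).$$
The products $*_s$ are uniformly bounded on bounded sets for $s\ge1$. Hence
$\nu_\chi(yy')\le C\max(\nu_\chi(y),\nu_\chi(y'))$, and by repeated halving
\begin{equation}\label{quasi}
\nu_\chi(y_1\cdots y_p)\le Cp^\kappa\max_i\nu_\chi(y_i).
\end{equation}

The next two lemmas describe, from outside and from inside, the points at
which $\chi$ is almost as large as the length permits.

\begin{lm}\label{outer}
There are $\epsilon,C>0$ with the following property. If $\chi\in\M$,
$|g|\le l$ and $\chi(g)\ge vl-\epsilon$, then $g=uyu'$ with $u,u'\in N$,
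$y\in S_0$ and
$$\|u\|,\|u'\|\le C,\qquad\nu_\chi(y)\le C\sqrt{1+l}.$$
\end{lm}

\begin{proof}
Join $1$ to $g$ by a curve on $[0,l]$ whose left trivialized velocity $w$
in $G$ satisfies $\|w\|\le1$. Then
$$\int_0^l\|w-H_\chi^0\|^2\le2\int_0^l\Big(1-\frac{\chi(w)}v\Big)
\le\frac{2\epsilon}v .$$
Conjugate this curve in $G$ by $q_\chi$. The new curve $\gamma$ satisfies
$\gamma^{-1}\dot\gamma=H(t)+\xi(t)$, with $H(t)\in TH_\chi$ and
$\int\|\xi\|^2\le C\epsilon$. Since
$g=q_\chi^{-1}\gamma(l)\,\theta(g)(q_\chi)$, it suffices to decompose
$\gamma(l)$.

Let $\s^\pm\subset\n$ be the sum of the $\s_\alpha$ with
$\pm\alpha(H_\chi)>0$, so that $\s=\s^-\oplus\s_0\oplus\s^+$. Triangularize
$\ad\s_0$ on each $\s_\alpha$ and rescale the basis. This gives an inner
product, used for the rest of the proof, and a number $\eta>0$ such that
$$\pm\langle[X,Y],Y\rangle\ge2\eta\|Y\|^2\qquad
(X\in TH_\chi,\ Y\in\s^\pm).$$
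We have $\gamma=u^-yu^+$ if the curves $u^\pm$ in $\exp\s^\pm$ and $y$ in
$S_0$ start at $1$ and solve
$$\dot u^+(u^+)^{-1}=Z_+,\qquad y^{-1}\dot y=Z_0,\qquad
(u^-)^{-1}\dot u^-=\Ad(y)Z_- ,$$
where $Z_-,Z_0,Z_+$ are the components of $\Ad(u^+)(H(t)+\xi)$.

Write $u^+=\exp Y$. As long as $Y$ is small, the first equation reads
$\dot Y=-[H(t),Y]+O(\|Y\|^2+\|\xi\|)$, and so
$$\tfrac d{dt}\|Y\|^2\le-2\eta\|Y\|^2+C\|Y\|\,\|\xi\|\le C\|\xi\|^2 .$$
For small $\epsilon$, the solution $Y$ therefore exists and stays small on
$[0,l]$. Since $\Ad(u^+)H(t)\in H(t)+\s^+$, we get $Z_0=H(t)+O(\|\xi\|)$
and $Z_-=O(\|\xi\|)$. The norm of $\Ad y(t)$ on $\s^-$ is thus at most
$\exp(-2\eta t+C\int_0^t\|\xi\|)\le Ce^{-\eta t}$. Consequently $u^-$ has
bounded length.

Finally put $s=\sqrt{1+l}$. With respect to $*_s$, the curve
$\delta_s^{-1}y$ has left trivialized velocity
$\delta_s^{-1}Z_0=O(s^{-2}+s^{-1}\|\xi\|)$, which is bounded in $L^1[0,l]$.
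In graded coordinates the corresponding differential equation is
triangular, with polynomial coefficients which are bounded uniformly in
$s$. Hence $\delta_s^{-1}y(l)$ is bounded.
\end{proof}

\begin{lm}\label{inner}
For each $\chi\in\M$ there is a nonempty open $T$-invariant set
$O_\chi\subset\{x\in S_0:\chi(x)>0\}$ such that, for all large $s$,
$$|y|\le\chi(y)/v+C\qquad\text{for all }y\in\delta_sO_\chi .$$
\end{lm}

\begin{proof}
Conjugating the metric by $q_\chi$ changes $|\cdot|$ by a bounded amount.
So we may assume that $H=H_\chi$ is the unit normal of $\ker\chi$. Consider
the nonzero roots $\beta$ for which $H$ has a nonzero $\g_\beta$-component.
By \eqref{position} they vanish at $H$. Hence they are purely imaginary and
vanish on $\f_2$, so none of them vanishes identically on $E_1$. Let
$\mathcal X\subset E_1$ be the complement of their kernels. It is dense and
$T$-invariant. Let $\bar H$ be the mean of the orbit $TH'$. Note also that
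$\dot\theta(H)H=0$, by \eqref{position}.

For $X\in\mathcal X\cup\{0\}$ and $t>0$, a \emph{move} of duration $t$
prolongs a curve $\gamma$ in $S_0$ for the time $s^2t$ according to
$$\gamma^{-1}\dot\gamma=\theta(\gamma)H+X/s .$$
The velocity in $G$ is $H+\theta(\gamma)^{-1}X/s$, and its two terms are
orthogonal. So the move has length at most $s^2t+Ct\|X\|^2$, and it
increases $\chi$ by $vs^2t$.

We call $\theta(\gamma)H$ the \emph{heading}. If it equals $\vartheta H$ at
the start of a move, with $\vartheta\in T$, then it equals
$e^{s\sigma\dot\theta(X)}\vartheta H$ after the time $s^2\sigma$. The
rescaled curve $\delta_s^{-1}\gamma(s^2\sigma)$ therefore has
$*_s$-velocity
$$X+e^{s\sigma\dot\theta(X)}\vartheta H'+O(1/s).$$
For a \emph{straight} move, $X=0$, the heading is constant and the rescaled
increment is $\exp_\infty(t\vartheta H')+o(1)$. Here $\exp_\infty$ is the
exponential map of $S_\infty$. For a \emph{turning} move, $X\in\mathcal X$,
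the function $e^{s\sigma\dot\theta(X)}\vartheta H'-\bar H$ of $\sigma$ has
a primitive of size $O(1/s)$. By integration by parts and Gronwall's lemma,
the rescaled increment is $\exp_\infty(t(X+\bar H))+o(1)$. The errors are
uniform in $\vartheta$, for bounded $t$ and for $X$ in a compact subset of
$\mathcal X$.

Now consider words in $S_\infty$ of the form
$$F(t)=\exp_\infty(t_1Z_1)\cdots\exp_\infty(t_pZ_p),\qquad t_i>0,$$
with straight letters $Z_i\in TH'$ and turning letters
$Z_i\in\mathcal X+\bar H$. The right trivialized derivative in $t_i$ is
$\Ad(g_i)Z_i$, where $g_i$ is the product of the preceding factors. It does
not change when the word is prolonged. The letters generate the Lie algebra
of $S_\infty$, so the values of the words form a Zariski dense semigroup
$\Gamma$. For any $g\in S_\infty$, the vectors $\Ad(gg')Z$ with
$g'\in\Gamma$ and $Z\in TH'$ thus span the ideal $\mathfrak j$ generated by
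$TH'$. By repeated prolongation we find a word in which the derivatives
belonging to straight letters span $\mathfrak j$. Modulo $\mathfrak j$ the
turning letters generate the Lie algebra. By the same argument we can
append turning letters only, until their derivatives span the quotient.

Keeping some of the $t_i$ fixed, we obtain a word $F$ which maps a small
closed ball $P$ of free durations diffeomorphically onto a neighbourhood of
a point $x_0$ with $\chi(x_0)>0$. In this word no turning letter with free
duration precedes a straight letter. For $\vartheta\in T$, the word
$\vartheta F$ has the same form.

We realize $\vartheta F$ by moves. Given $\epsilon'>0$, choose a finite set
$Y\subset\exp\h$ such that $\theta(Y)$ is $\epsilon'$-dense in $T$. Before
each straight move, multiply on the right by an element $y\in Y$ which
brings the heading within $C\epsilon'$ of the required one. As
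$gy=g\circ y$, this adds a bounded amount to the length. It is negligible
after rescaling. Straight moves do not change the heading, so these
elements $y$ can be chosen independently of the free durations. The
endpoint $\gamma_s(t)$ is thus continuous in $t\in P$, and
$$\|\delta_s^{-1}\gamma_s(t)-\vartheta F(t)\|\le C\epsilon'+o(1)$$
uniformly in $t$ and $\vartheta$. Fix a small $\epsilon'$. By Brouwer's
theorem there is an open neighbourhood $O\subset\{\chi>0\}$ of $x_0$,
independent of $\vartheta$, such that
$\delta_s^{-1}\gamma_s(P)\supset\vartheta O$ for all large $s$. Moreover
$$|\gamma_s(t)|\le s^2\sum t_i+C\le\chi(\gamma_s(t))/v+C .$$
So $O_\chi=TO$ has the required property.
\end{proof}

Any fixed dilate of $O_\chi$ satisfies the lemma as well.

We now parametrize the whole ball. Put $m=n^2+1$ and
$$\Phi:N^{m+1}\times S_0^m\to S,\qquad
\Phi(u,y)=u_0y_1u_1\cdots y_mu_m .$$
We also allow $u_j\in N_\C$. Then $\Phi$ takes values in the simply
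connected complexification of $S$.

\begin{lm}\label{normal}
There is an integer $\kappa$ such that, for $r\ge1$, every $g\in B_r$ can
be written as $\Phi(u,y)$, with $u\in N_\C^{m+1}$ and $y\in S_0^m$, in such
a way that the following holds. For every
$\psi=(\psi_1,\dots,\psi_m)\in\W^m$ the number
$$k_\psi=2+vr-\sum_j\psi_j(y_j)$$
is at least $2$, all $u_j$ satisfy $\|u_j\|\le k_\psi^\kappa$, and
$$\|y_j\|\le k_\psi^\kappa\quad\text{if }\psi_j\notin\M,\qquad
\nu_{\psi_j}(y_j)\le k_\psi^\kappa\sqrt r\quad\text{if }\psi_j\in\M .$$
\end{lm}

\begin{proof}
Let $\gamma:[0,r]\to G$ join $1$ to $g$ with speed at most $1$. For
$\chi\in\W$ define the defect of an interval $I=[a,b]$ by
$$d_\chi(I)=v(b-a)-\chi(\gamma(b))+\chi(\gamma(a)).$$
It is nonnegative, additive and continuous in the endpoints. Unless
$\chi=\chi'\in\M$, we have $\|\chi+\chi'\|<2v$, and hence
\begin{equation}\label{defect}
b-a\le C\big(d_\chi(I)+d_{\chi'}(I)\big).
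\end{equation}
Let $k_0$ be the minimum of $2+\sum_jd_{\psi_j}(I_j)$ over all
$\psi\in\W^m$ and all divisions of $[0,r]$ into $m$ consecutive, possibly
degenerate, intervals $I_j$.

By \eqref{defect}, a minimizing division can be refined into $p\le Ck_0$
\emph{pieces} of the following two kinds. A piece either has length at most
$1$, or it is \emph{$\chi$-straight} for some $\chi\in\M$, which means that
$d_\chi\le\epsilon$ on it. The element $g$ is the product in $S$ of
$T$-translates of the increments of $\gamma$ over the pieces. Using
$S=NS_0$ for the first kind and Lemma \ref{outer} for the second, we get
$$g=n_1b_1n_2\cdots n_pb_pn_{p+1}$$
with bounded $n_i\in N$ and with $b_i\in S_0$. Here $b_i$ is bounded for a
piece of the first kind, and $\nu_\chi(b_i)\le C\sqrt{1+l}$ for a
$\chi$-straight piece of length $l$.

Apply \eqref{sparse2} to $n_1b_1\cdots n_pb_p$. This gives $g=\Phi(u,y)$
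with $\|u_j\|\le Cp^\kappa$, where the $y_j$ arise by cutting the word
$b_1\cdots b_p$ into $m$ subwords. These correspond to a new division
$I_1',\dots,I_m'$ of $[0,r]$. For every $\psi\in\W^m$ we have
$$k_\psi=2+\sum_jd_{\psi_j}(I_j')\ge k_0\ge2 .$$
In particular $p\le Ck_\psi$, which proves the bound on the $u_j$.

By \eqref{defect}, a $\chi$-straight piece in $I_j'$ with $\chi\ne\psi_j$
has length at most $Ck_\psi$. Its factor $b_i$ thus has norm at most
$k_\psi^\kappa$. If $\psi_j\notin\M$, this bound holds for all factors of
$y_j$. If $\psi_j\in\M$, all factors of $y_j$ satisfy
$\nu_{\psi_j}(b_i)\le k_\psi^\kappa\sqrt r$. In both cases \eqref{quasi}
gives the bound on $y_j$, after enlarging $\kappa$.
\end{proof}

We can now define the exponent $D$. Let $\omega$ be the right invariant
volume form of $S$. For $u\in N$ the entries of $\Lambda(u)$ are
polynomials. For $y\in S_0$ the entries of $\Lambda(y)$ are combinations of
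the functions $e^{\chi(y)}$, $\chi\in\W$, with polynomial coefficients. So
\eqref{jac} gives a finite expansion
\begin{equation}\label{expand}
\Phi^*\omega=\sum_{\psi\in\W^m}e^{\psi_1(y_1)+\dots+\psi_m(y_m)}\,\omega_\psi ,
\end{equation}
in which the $\omega_\psi$ are $n$-forms on $\n^{m+1}\times\s_0^m$ with
polynomial coefficients. By holomorphic continuation it remains valid for
complex $u$.

Given $\psi\in\W^m$, put $J=\{j:\psi_j\in\M\}$. If $J\ne\emptyset$, let
$i=\min J$ and let $P_\psi$ be the affine space of all
$(u,x,\tau)\in\n^{m+1}\times\s_0^m\times\R$ with
$\sum_{j\in J}\psi_j(x_j)=v$. For $s>0$ define an affine isomorphism
$L_{\psi,s}:P_\psi\to\n^{m+1}\times\s_0^m$, $(u,x,\tau)\mapsto(u,y)$, by
$$y_j=x_j\ \ (j\notin J),\qquad
y_j=\delta_s^{\psi_j}x_j\ \ (j\in J\setminus\{i\}),\qquad
y_i=\delta_s^{\psi_i}x_i+\tau H'_{\psi_i}.$$
By \eqref{scale},
\begin{equation}\label{height}
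\sum_{j\in J}\psi_j(y_j)=v(s^2+\tau).
\end{equation}
If $J=\emptyset$, let $L_{\psi,s}$ be the identity. Each form
$L_{\psi,s}^*\omega_\psi$ is a polynomial in $s$. Giving the zero
polynomial the degree $0$, we set
\begin{equation}\label{defD}
D=\max_{\psi\in\W^m}\ \deg_s L_{\psi,s}^*\omega_\psi .
\end{equation}

\begin{thm}\label{order}
Let $G$ be a simply connected solvable Lie group of exponential growth with
a left invariant Riemannian metric. Let $v=\max_{\|H\|=1}\tr^+(\ad H)$, and
let $D$ be the integer \eqref{defD}. Then
$$c\,r^{D/2}e^{vr}\le\vol(B_r)\le C\,r^{D/2}e^{vr}
\qquad\text{for all }r\ge1 .$$
\end{thm}

\begin{proof}
\emph{The upper bound.} Let $X_r$ be the set of all
$(u,y)\in N_\C^{m+1}\times S_0^m$ with $\Phi(u,y)\in S$ which satisfy the
inequalities of Lemma \ref{normal} for every $\psi$. The maps
$\Phi:X_r\to S$ form a definable family, and $B_r\subset\Phi(X_r)$. Choose
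$\Sigma_r\subset X_r$ as in Lemma \ref{section}. For an integer $k\ge2$ let
$\Sigma_{r,\psi,k}$ be the part of $\Sigma_r$ where $k\le k_\psi<k+1$. By
\eqref{expand},
$$V(r)\le\sum_{\psi\in\W^m}\ \sum_{k\ge2}e^{2+vr-k}
\int_{\Sigma_{r,\psi,k}}|\omega_\psi| .$$
Put $s=\sqrt r$, and extend $L_{\psi,s}$ to complex $u$. On
$L_{\psi,s}^{-1}(\Sigma_{r,\psi,k})$ all coordinates are bounded by
$k^\kappa$. For $J=\emptyset$ this is Lemma \ref{normal}. Otherwise it
follows from that lemma and from the identity
$v\tau=2-k_\psi-\sum_{j\notin J}\psi_j(y_j)$ given by \eqref{height}. On
this set the form $L_{\psi,s}^*\omega_\psi$ thus has norm at most
$Ck^\kappa s^D$. By Lemma \ref{section}, the set has $n$-dimensional
measure at most $Ck^\kappa$. Therefore
$$V(r)\le Cr^{D/2}e^{vr}\sum_{k\ge2}k^\kappa e^{-k}.$$

\emph{The lower bound.} For $D=0$ it is contained in Theorem \ref{rate}.
Let $D>0$, and fix $\psi$ attaining the maximum in \eqref{defD}. Then
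$J\ne\emptyset$. Put $\Phi_s=\Phi\circ L_{\psi,s}$, the composite map. Let
$\mathcal U$ be any nonempty, relatively compact open subset of
$\{(u,x,\tau)\in P_\psi:\psi_j(x_j)>0\text{ for all }j\in J\}$. We claim
that
\begin{equation}\label{open}
\mu(\Phi_s(\mathcal U))\ge c(\mathcal U)\,s^De^{vs^2}
\qquad\text{for all large }s .
\end{equation}

Pull back \eqref{expand} by $L_{\psi,s}$. Consider a term with index
$\psi'$ such that $\psi_j'\ne\psi_j$ for some $j\in J$. By \eqref{gap} and
\eqref{scale}, it is $O(e^{(v-c)s^2})$ on $\mathcal U$. The other terms add
up to
$$e^{vs^2}\sum_{\psi'|_J=\psi|_J}
\exp\Big(v\tau+\sum_{j\notin J}\psi'_j(x_j)\Big)\,
L_{\psi,s}^*\omega_{\psi'} .$$
Distinct elements of $\W$ have distinct restrictions to $\s_0$, so the
exponentials in this sum are linearly independent over the polynomials. The
sum is therefore a polynomial in $s$ of degree at least $D$. Its leading
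coefficient is a nonzero real analytic $n$-form on $P_\psi$. Hence there is
a small compact affine $n$-cube in $\mathcal U$ to which this form
restricts without zeros. On this cube $|\Phi_s^*\omega|\ge cs^De^{vs^2}$
for large $s$. The restrictions of the $\Phi_s$ to the cube then have
finite fibres. They form a definable family, so the cardinality of these
fibres is bounded independently of $s$. The change of variables formula
gives \eqref{open}.

After replacing the sets $O_\chi$ by dilates, $P_\psi$ contains points with
$x_j\in O_{\psi_j}$ for all $j\in J$. Choose $\mathcal U$ relatively
compact in the set of these points. On $\mathcal U$ we have
$y_j\in\delta_s^{\psi_j}O_{\psi_j}$ for all $j\in J$ and all large $s$. For
$j=i$ this follows from
$y_i=\delta_s^{\psi_i}(x_i+s^{-2}\tau H'_{\psi_i})$. The remaining factors
of $\Phi_s$ are bounded. Rewrite $\Phi_s$ as a product in $G$ of
$T$-translates of its factors. Since the $O_\chi$ are $T$-invariant, Lemma
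\ref{inner} and \eqref{height} give $\Phi_s(\mathcal U)\subset B_{s^2+C}$.
Now \eqref{open} completes the proof.
\end{proof}

When there is only one direction of maximal growth, $D$ is given by a
formula of Bass--Guivarc'h type. Put $Q_\chi=\sum_{j\ge1}\dim\f_j$, where
$(\f_j)$ is the filtration attached to $\chi$.

\begin{coro}\label{explicit}
We have $D\ge Q_\chi-2$ for every $\chi\in\M$. If $\M=\{\chi\}$, then
$D=Q_\chi-2$.
\end{coro}

\begin{proof}
Let $S^\pm=\exp\s^\pm$, with $\s^\pm$ as in the proof of Lemma \ref{outer}.
The exponential map of $S$ is bijective, so $S^-\cap S_0S^+=\{1\}$. The
multiplication $S^-\times S_0\times S^+\to S$ is therefore an open
embedding. It pulls $\mu$ back to a multiple of
$e^{\chi(y)}du^-dy\,du^+$, because $\det(\Ad y|_{\s^+})=e^{\chi(y)}$. Note
also that $\det\delta_s=s^{Q_\chi}$.

Dilate $O_\chi$ so that it meets $\{\chi=v\}$. Consider the points
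$u^-yu^+$ with $\|u^\pm\|\le1$, $y\in\delta_sO_\chi$ and
$|\chi(y)-vs^2|\le1$. They lie in $B_{s^2+C}$, and they fill a set of
measure at least $cs^{Q_\chi-2}e^{vs^2}$. Hence $D\ge Q_\chi-2\ge0$.

Now let $\M=\{\chi\}$. We may assume $D>0$. In \eqref{open} choose
$\mathcal U$ so that all $u_j$, and all $x_j$ with $j\notin J$, are close
to the identity. Then $\Phi_s$ is an alternating product of elements close
to $1$ and of the $y_j$ with $j\in J$. An element $w$ close to $1$ can be
written as $w^-w^0w^+$, with factors in $S^-,S_0,S^+$ close to $1$. For
$y,y'\in S_0$ we then have
$$y\,w\,y'=(yw^-y^{-1})\,(yw^0y')\,(y'^{-1}w^+y').$$
If $\nu_\chi(y)\le Cs$, $\chi(y)\ge cs^2$ and $s$ is large, then by
\eqref{scale} the operator $\Ad y$ contracts $\s^-$ and its inverse
contracts $\s^+$. Applying the identity repeatedly, from left to right, we
write each point of $\Phi_s(\mathcal U)$ as $u^-yu^+$ with
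$$\|u^\pm\|\le C,\qquad\nu_\chi(y)\le Cs,\qquad|\chi(y)-vs^2|\le C .$$
These points fill a set of measure at most $Cs^{Q_\chi-2}e^{vs^2}$. So
\eqref{open} gives $D\le Q_\chi-2$.
\end{proof}

Remarks: If $\M$ contains both $\chi$ and $-\chi$, then $\sum\alpha_i=0$.
So on a non-unimodular group, $\M$ has a single element for an open dense
set of left invariant metrics. For a symmetric space of noncompact type,
each element of $\M$ has the form $\frac12(\rho+w\rho)$ with $w$ in the
Weyl group, and hence $\M=\{\rho\}$. Corollary \ref{explicit} gives
$D=\operatorname{rank}-1$, in agreement with \cite{Kni}.

In contrast to the degree of polynomial growth, $D$ depends on the metric.
Let $\g$ have the basis $H,Y,R,X_1,X_2$, with nonzero brackets $[H,Y]=Y$,
$[R,X_1]=X_2$ and $[R,X_2]=-X_1$. If this basis is orthonormal, then
$\f_2=\R H$ and the volume is comparable to $r^{3/2}e^r$. If $H$ is
replaced by $H+X_1$ in the orthonormal basis, then $\f_2$ is spanned by
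$H,X_1,X_2$ and the volume is comparable to $r^{5/2}e^r$.

The inequality in Corollary \ref{explicit} can be strict, because curves
which switch from one direction of maximal growth to another can contribute
more volume than the almost straight ones. Let $H,X,Y,Z$ be orthonormal,
with nonzero brackets $[H,X]=X$, $[H,Y]=-Y$ and $[X,Y]=Z$. Then $v=1$, and
$Q_\chi-2=1$ for both elements of $\M$. The points
$$\exp(aY)\exp(tH)\exp(bX)\exp((t-r)H)\exp(a'Y),$$
with $a,a'\in[0,1]$, $b\in[1,2]$ and $t\in[0,r]$, lie in $B_{r+4}$. This
parametrization is injective and has Jacobian $2be^r$. So
$V(r+4)\ge3re^r$, and $D\ge2$.

\end{document}
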